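\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\UU}{\mathrm{U}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Symp}{\mathrm{Sp}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\x}{\bar{x}}
\newcommand{\z}{\bar{z}}

\title[Factorization theorems for heat traces]
{Factorization theorems for heat traces of classical groups, with applications to symmetric spaces and fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the heat trace of a complex Stiefel manifold is the product of the heat trace of a real Stiefel manifold and an explicit series. We also factorize the heat kernel of an odd unitary group at elements whose eigenvalues, with one exception, occur in reciprocal pairs. It follows that the Laplace spectrum of a closed Riemannian manifold determines neither whether the manifold is locally symmetric nor whether it is simply connected. Specifically, the symmetric space $\UU(2)\times S^2$ is isospectral to the product of $\SO(3)$ and a Berger sphere, and every finitely generated abelian group is the fundamental group of a manifold isospectral to a simply connected one.
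\end{abstract}
\maketitle

\section{Introduction}
A property of closed connected Riemannian manifolds is called \emph{audible} if it is determined by the eigenvalues, with multiplicities, of the Laplacian on functions. Since Milnor's isospectral tori~\cite{Mil}, much of spectral geometry has been devoted to deciding which properties are audible. Two basic cases have remained undecided: whether one can hear that a manifold is locally symmetric (see Arias-Marco and Schueth~\cite{AS1,AS2}), and whether one can hear that it is simply connected. We answer both questions in the negative.

The answers come from Theorems~\ref{thm1} and~\ref{thm2}, which split heat traces associated with unitary groups into an orthogonal factor and a symplectic factor. For the natural metrics fixed in Section~\ref{traces}, the theorems have these consequences.
\begin{itemize}
\item The six-dimensional symmetric space $\UU(2)\times S^2$ is isospectral to a manifold which is not locally symmetric (Corollary~\ref{corsym}).
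\item The groups $\UU(2m+1)$ and $\SO(2m+2)\times\Symp(m)$ are isospectral with bi-invariant metrics, although their Lie algebras differ (Corollary~\ref{corgroups}).
\item Every cyclic group, finite or infinite, is the fundamental group of an eight-dimensional manifold which is isospectral to a simply connected one (Corollary~\ref{corpi}).
\item In dimension seven, there are isospectral simply connected manifolds which are not homotopy equivalent (Corollary~\ref{corhigher}).
\end{itemize}

Several earlier results suggested that symmetric spaces might be recognizable from their spectra. Tanno~\cite{Tan} showed that round spheres of dimension at most six are spectrally determined. Gordon, Schueth and Sutton~\cite{GSS} showed that bi-invariant metrics are spectrally isolated among left-invariant ones. In the other direction, isospectral closed manifolds need not be locally isometric (Gordon~\cite{Gor}), and neither local homogeneity (Szab\'o~\cite{Sza}) nor weak local symmetry~\cite{AS1} is audible. For local symmetry itself, counterexamples were known only among manifolds with boundary; see Gordon and Szab\'o~\cite{GSz}.

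On the topological side, Vign\'eras~\cite{Vig} found isospectral manifolds with non-isomorphic infinite fundamental groups. The first simply connected isospectral manifolds are due to Schueth~\cite{Sch}, and normal homogeneous ones were constructed by Sutton~\cite{Sut}. An, Yu and Yu~\cite{AYY} obtained simply connected pairs which are not homeomorphic, the smallest having dimension~26. This account of what was known is given to the best of our knowledge, and may not reflect recent preprints.

Our method comes from Ayyer and Behrend~\cite{AB}, who extended work of Ciucu and Krattenthaler~\cite{CK}. They factorized certain Schur polynomials in variables $x_i,x_i^{-1}$ by using the symmetry $x_i\leftrightarrow x_i^{-1}$ to split Weyl's determinant, as in
\begin{equation}\label{block}
\det\begin{pmatrix}A&B\\B&A\end{pmatrix}=\det(A+B)\,\det(A-B).
\end{equation}
For a single character, this requires a highest weight with a matching symmetry. A heat trace is a sum over all highest weights, and our observation is that the whole sum is one determinant which has the required symmetry.

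The closest earlier work in geometry is~\cite{AYY}. There, a determinant factorization of the same kind shows that $\UU(2m+1)$ and $\SO(2m+2)\times\Symp(m)$, as \emph{isotropy} groups in $\mathrm{SU}(4m+2)$, give isospectral quotients. In the present paper, these are the groups which act. Splitting a moment determinant into even and odd parts is also a familiar device in random matrix theory; see Forrester~\cite{For}, and Edelman and La Croix~\cite{EL}.

Section~\ref{traces} fixes the metrics and collects the standard facts that we need. The factorizations are stated in Section~\ref{results} and proved in Section~\ref{proofs}. Their geometric consequences are derived in Section~\ref{applications}.

\section{Heat traces of classical groups}\label{traces}
Throughout, $0<q<1$ and $\x=x^{-1}$, and all manifolds are closed and connected. If the Laplacian of $M$ has eigenvalues $0=\mu_0<\mu_1\le\mu_2\le\ldots$, then the \emph{heat trace} of $M$ is
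\[Z_M(q)=\sum_{i\ge0}q^{\mu_i}.\]
Manifolds $M$ and $N$ are isospectral if and only if $Z_M=Z_N$, and we then write $M\sim N$. We have $Z_{M\times N}=Z_MZ_N$. If $M^\ast$ denotes $M$ with its metric tensor halved, then $Z_{M^\ast}(q)=Z_M(q^2)$.

We give $\UU(n)$ the bi-invariant metric defined by $-\operatorname{tr}(XY)$. We give $\SO(n+1)$ and the compact symplectic group $\Symp(m)\subset\UU(2m)$ the bi-invariant metrics defined by $-\frac12\operatorname{tr}(XY)$. In each case, the usual coordinates on the weight space are orthonormal. Products carry the product metric, and a quotient $G/H$ carries the metric which makes $G\to G/H$ a Riemannian submersion. Smaller classical groups are embedded in larger ones as diagonal blocks. For example, $\SO(n+1)/\SO(n)$ is the unit sphere $S^n$.

For $n\ge0$, let $\Lambda_n=\Z+\frac{n-1}{2}$. We define sets $L_n^U$, $L_n^O$ and $L_n^S$ of tuples $l=(l_1,\ldots,l_p)$ with entries in $\Lambda_n$ as follows.
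\[\begin{array}{c|c|l}
\text{set}&p&\text{condition}\\\hline
\rule{0mm}{5mm}L_n^U&n&l_1>\ldots>l_p\\[1mm]
L_n^O,\ n\text{ even}&n/2&l_1>\ldots>l_p>0\\[1mm]
L_n^O,\ n\text{ odd}&(n+1)/2&l_1>\ldots>l_{p-1}>|l_p|\\[1mm]
L_n^S&\lfloor n/2\rfloor&l_1>\ldots>l_p>0
\end{array}\]
Each set contains the tuple $\rho$ with entries $\rho_i=\frac{n+1}{2}-i$. The sets $L_n^U$, $L_n^O$ and $L_{2m+1}^S$ index the irreducible representations $V_l$ of $\UU(n)$, $\SO(n+1)$ and $\Symp(m)$, respectively, where $V_l$ has highest weight $l-\rho$ and character $\chi_l$.

Let $X\in\{U,O,S\}$. For $l'\in L_{n-1}^X$ and $l\in L_n^X$, write $l'\prec l$ if
\begin{equation}\label{interlace}
l_i>l'_i>l_{i+1}\quad\text{for every entry $l'_i$ of $l'$.}
\end{equation}
Three conventions apply in~\eqref{interlace}, with $p$ the length of $l$. If $X=O$ and $n$ is odd, then $l_p$ is replaced by $|l_p|$. If $X=O$ and $n$ is even, then $l_{p+1}=-l_p$. If $X=S$ and $n$ is odd, then $l_{p+1}=0$.

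For $0\le k\le n$, let $N^X_{n,k}(l)$ be the number of chains
\[\rho=l^{(k)}\prec l^{(k+1)}\prec\ldots\prec l^{(n)}=l,\qquad l^{(j)}\in L_j^X.\]
These chains are Gelfand--Tsetlin patterns in shifted coordinates. For $X=S$ and $n$ even, they are the patterns associated with Proctor's odd symplectic groups~\cite{Pro}. Writing $|l|^2=\sum_il_i^2$, we define
\begin{equation}\label{Bdef}
B_{n,k}(q)=\sum_{l\in L_n^S}N^S_{n,0}(l)\,N^S_{n,k}(l)\,q^{|l|^2-|\rho|^2}.
\end{equation}

We shall use the following standard facts.
\begin{itemize}
\item The classical branching rules~\cite[Sec.~8.1]{GW} give the dimensions of spaces of fixed vectors as
\begin{equation}\label{branch}
\begin{gathered}
\dim V_l^{\UU(k)}=N^U_{n,k}(l),\qquad\dim V_l^{\SO(k+1)}=N^O_{n,k}(l),\\
\dim V_l^{\Symp(j)}=N^S_{2m+1,2j+1}(l).
\end{gathered}
\end{equation}
Since $L_0^S$ and $L_1^S$ contain only the empty tuple, $N^S_{n,1}=N^S_{n,0}$. Hence, $\dim V_l=N^X_{n,0}(l)$ for all three groups.
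\item For one of these groups $G$, or a product of them, and for $g\in G$, let
\[Z_G(q;g)=\sum_l\dim V_l\;\chi_l(g)\,q^{|l|^2-|\rho|^2}.\]
This is the heat kernel of $G$ multiplied by its volume. By the Peter--Weyl theorem and the formula for Casimir eigenvalues~\cite[Ch.~5]{Wal}, every closed subgroup $H$ satisfies
\begin{equation}\label{PW}
Z_{G/H}(q)=\sum_l\dim V_l\,\dim V_l^H\,q^{|l|^2-|\rho|^2}=\int_HZ_G(q;h)\,dh,
\end{equation}
where $dh$ is the Haar probability measure.
\item Write elements of the standard maximal tori as tuples $z$ of complex numbers of modulus~$1$, and let $n=2m+1$. Weyl's formulae~\cite[Ch.~24]{FH} for $\UU(n)$, $\SO(n+1)$ and $\Symp(m)$ express $\chi_l(z)$, respectively, as
\begin{equation}\label{Weyl}
\frac{\det\bigl(z_i^{l_j}\bigr)}{\det\bigl(z_i^{\rho_j}\bigr)},\qquad
\frac{\det\bigl(z_i^{l_j}+\z_i^{l_j}\bigr)+\det\bigl(z_i^{l_j}-\z_i^{l_j}\bigr)}{\det\bigl(z_i^{\rho_j}+\z_i^{\rho_j}\bigr)},\qquad
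\frac{\det\bigl(z_i^{l_j}-\z_i^{l_j}\bigr)}{\det\bigl(z_i^{\rho_j}-\z_i^{\rho_j}\bigr)}.
\end{equation}
\end{itemize}

It follows from~\eqref{Bdef}--\eqref{PW} that
\begin{equation}\label{Bprops}
B_{n,1}=B_{n,0},\qquad B_{2m+1,2j+1}=Z_{\Symp(m)/\Symp(j)},\qquad B_{2,0}(q)=\sum_{a\ge0}q^{a(a+1)}.
\end{equation}

\section{Main results}\label{results}
We give the results first as identities between series, and then as statements about isospectral manifolds. The proofs are deferred to Section~\ref{proofs}.

\subsection{Statements in terms of heat traces}

\begin{theorem}\label{thm1}
For any integers $0\le k<n$,
\begin{equation}\label{fact1}
Z_{\UU(n)/\UU(k)}(q)=Z_{\SO(n+1)/\SO(k+1)}(q)\;B_{n,k}(q).
\end{equation}
\end{theorem}

\begin{theorem}\label{thm2}
For any $m\ge1$, and any complex numbers $x_1,\ldots,x_m,y$ of modulus~$1$,
\begin{multline}\label{fact2}
Z_{\UU(2m+1)}(q;x_1,\ldots,x_m,\x_1,\ldots,\x_m,y)\\
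=Z_{\SO(2m+2)}(q;x_1,\ldots,x_m,y)\;Z_{\Symp(m)}(q;x_1,\ldots,x_m).
\end{multline}
\end{theorem}

For two small even values of $n$, the last factor in~\eqref{fact1} satisfies further identities.

\begin{proposition}\label{prop}
We have
\begin{align}
\label{B2}B_{2,0}(q)^2&=Z_{S^1}(q^2)\,B_{2,0}(q^2),\\
\label{B4}B_{4,0}(q)&=Z_{\Symp(1)}(q^2)\,Z_{\SO(3)}(q^2).
\end{align}
\end{proposition}

We add three comments.
\begin{itemize}
\item The variable $y$ in~\eqref{fact2} is unrestricted. This freedom will let us prescribe fundamental groups.
\item The series $B_{n,k}$ need not be the heat trace of a manifold. For example, by Weyl's law $B_{2,0}$ could only belong to a circle, but all of its multiplicities are~$1$. Such a factor is still useful, because it occurs in~\eqref{fact1} for both $k=0$ and $k=1$.
\item Equation~\eqref{B2} is a classical theta function identity, written $\psi(q)^2=\varphi(q)\psi(q^2)$ in Ramanujan's notation.
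\end{itemize}

\subsection{Statements in terms of isospectral manifolds}
Comparing the cases $k=0$ and $k=1$ of~\eqref{fact1}, and using $B_{n,1}=B_{n,0}$, gives
\begin{equation}\label{iso1}
\UU(n)\times\bigl(\SO(n+1)/\SO(2)\bigr)\;\sim\;\SO(n+1)\times\bigl(\UU(n)/\UU(1)\bigr),\qquad n\ge2.
\end{equation}
If $n$ and $k$ are both odd, then~\eqref{fact1} and~\eqref{Bprops} give, for $0\le j<m$,
\begin{equation}\label{iso2}
\UU(2m+1)/\UU(2j+1)\;\sim\;\bigl(\SO(2m+2)/\SO(2j+2)\bigr)\times\bigl(\Symp(m)/\Symp(j)\bigr).
\end{equation}

To restate Theorem~\ref{thm2}, write elements of the torus $T=\UU(1)^{m+1}$ as $(x,y)$, where $x=(x_1,\ldots,x_m)$. Define embeddings
\begin{alignat*}{2}
\alpha&\colon T\to\UU(2m+1),&\qquad\alpha(x,y)&=(x,\x,y),\\
\beta&\colon T\to\SO(2m+2)\times\Symp(m),&\beta(x,y)&=((x,y),x).
\end{alignat*}
Integrating~\eqref{fact2} over any closed subgroup $H$ of $T$, and using~\eqref{PW}, gives
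\begin{equation}\label{iso3}
\UU(2m+1)/\alpha(H)\;\sim\;\bigl(\SO(2m+2)\times\Symp(m)\bigr)/\beta(H).
\end{equation}

\section{Proofs}\label{proofs}
We write $F\doteq F'$ if $F=c\,q^eF'$ for constants $c\ne0$ and $e$ which do not depend on $q$ or on any torus variables. Both sides of~\eqref{fact1} and~\eqref{fact2} tend to~$1$ as $q\to0$. It therefore suffices to prove these equations with $\doteq$ in place of equality.

Call a function $f$ on $\Lambda_n$ \emph{of type $O$} if $f(-s)=(-1)^{n-1}f(s)$, and \emph{of type $S$} if $f(-s)=(-1)^nf(s)$. Every function is said to be \emph{of type $U$}. For functions of polynomial growth, let
\[\langle f,g\rangle=\sum_{s\in\Lambda_n}f(s)\,g(s)\,q^{s^2}.\]
In the next two lemmas, $p$ is the length of the tuples in $L_n^X$.

\begin{lemma}\label{lemCB}
If $f_1,\ldots,f_p,g_1,\ldots,g_p$ have type $X$ and polynomial growth, then
\[\sum_{l\in L_n^X}\det\bigl(f_j(l_i)\bigr)\det\bigl(g_j(l_i)\bigr)\,q^{|l|^2}\;\doteq\;\det_{1\le i,j\le p}\bigl(\langle f_i,g_j\rangle\bigr).\]
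\end{lemma}
\begin{proof}
Let $W$ be the group of permutations of $p$ coordinates if $X=U$. Let it be the group of signed permutations with evenly many sign changes if $X=O$ and $n$ is odd, and the group of all signed permutations otherwise. Then $L_n^X$ is a set of representatives for the free orbits of $W$ on $\Lambda_n^p$.

The summand is $W$-invariant, and it vanishes on the other orbits. Indeed, on such an orbit the matrices have two rows which agree up to sign, or else $X=S$, $n$ is odd and some $l_i=0$, which gives a zero row. Hence, the sum is $1/|W|$ times the sum over all of $\Lambda_n^p$. Expanding both determinants shows that the latter sum is $p!\,\det(\langle f_i,g_j\rangle)$.
\end{proof}

Let $(\delta f)(s)=f(s+\frac12)-f(s-\frac12)$, so that $\delta$ sends functions on $\Lambda_n$ to functions on $\Lambda_{n-1}$. Let $R_k$ be the $k$-element set $\{s\in\Lambda_k:|s|\le\frac{k-1}{2}\}$. For $0\le k\le n$, define
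\[F^X_{n,k}=\{f\colon\Lambda_n\to\mathbb{R}\text{ of type }X\;:\;\delta^{n-k}f\text{ vanishes outside }R_k\}.\]
These functions have polynomial growth, and $F^U_{n,0}$ consists of the polynomials of degree less than~$n$. Since $R_k=-R_k$, and $\delta$ anticommutes with the reflection $s\mapsto-s$, we have
\begin{equation}\label{split}
F^U_{n,k}=F^O_{n,k}\oplus F^S_{n,k}.
\end{equation}

\begin{lemma}\label{lemGT}
The space $F^X_{n,k}$ has dimension $p$. For any basis $f_1,\ldots,f_p$, there is a constant $c\ne0$ such that $N^X_{n,k}(l)=c\,\det(f_j(l_i))$ for all $l\in L_n^X$.
\end{lemma}
\begin{proof}
It is enough to treat one basis. We fix $k$ and use induction on $n$.

If $n=k$, then $F^X_{k,k}$ consists of the functions of type $X$ supported on $R_k$. Such a function is determined by its values at $\rho_1,\ldots,\rho_p$, which are arbitrary. Moreover, $\rho$ is the only element of $L_k^X$ with all entries in $R_k$. The determinant is therefore nonzero exactly when $l=\rho$, as required.

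Now let $n>k$. The map $\delta\colon F^U_{n,k}\to F^U_{n-1,k}$ is surjective, has the constants as its kernel, and respects~\eqref{split}. There are two cases.

Suppose first that the constants have type $X$. This happens if $X=U$, if $X=O$ and $n$ is odd, or if $X=S$ and $n$ is even. The tuples in $L^X_{n-1}$ then have length $p-1$. So $F^X_{n,k}$ has a basis $f_1,\ldots,f_p$ such that $f_p=1$ and $\delta f_1,\ldots,\delta f_{p-1}$ is a basis of $F^X_{n-1,k}$. In~\eqref{interlace}, the entries $l'_i$ range independently. Summing row by row gives
\[\sum_{l'\prec l}\;\det_{1\le i,j<p}\bigl(\delta f_j(l'_i)\bigr)=\det_{1\le i,j<p}\bigl(f_j(l_i)-f_j(l_{i+1})\bigr)=\det_{1\le i,j\le p}\bigl(f_j(l_i)\bigr).\]
For $X=O$, the replacement of $l_p$ by $|l_p|$ has no effect, because the $f_j$ are even.

In the remaining cases, functions of type $X$ on $\Lambda_n$ are odd, the tuples in $L^X_{n-1}$ have length~$p$, and $\delta\colon F^X_{n,k}\to F^X_{n-1,k}$ is bijective. For a basis $f_1,\ldots,f_p$ of $F^X_{n,k}$, we obtain
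\[\sum_{l'\prec l}\;\det_{1\le i,j\le p}\bigl(\delta f_j(l'_i)\bigr)=\det_{1\le i,j\le p}\bigl(f_j(l_i)-f_j(l_{i+1})\bigr).\]
Here $l_{p+1}$ is $-l_p$ or $0$, so the last row is $(2f_j(l_p))_j$ or $(f_j(l_p))_j$. Row operations reduce the determinant to $2\det(f_j(l_i))$ or $\det(f_j(l_i))$, respectively.

In both cases, the recursion $N^X_{n,k}(l)=\sum_{l'\prec l}N^X_{n-1,k}(l')$ completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
For each $X$, let $D^X=\det(\langle f_i,g_j\rangle)$, where $(f_i)$ is a basis of $F^X_{n,0}$ and $(g_j)$ is a basis of $F^X_{n,k}$. By~\eqref{Bdef}--\eqref{PW} and Lemmas~\ref{lemCB} and~\ref{lemGT},
\[Z_{\UU(n)/\UU(k)}\doteq D^U,\qquad Z_{\SO(n+1)/\SO(k+1)}\doteq D^O,\qquad B_{n,k}\doteq D^S.\]
By~\eqref{split}, we may form the two bases for $X=U$ by concatenating those for $X=O$ and $X=S$. A function of type $O$ and a function of type $S$ have opposite parities, so their pairing is zero. The matrix defining $D^U$ is thus block diagonal, with square blocks of sizes $\lceil n/2\rceil$ and $\lfloor n/2\rfloor$. Therefore, $D^U=D^OD^S$.
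\end{proof}

For even $n$, one can instead choose bases whose second halves are the reflections of their first halves. The last step is then precisely~\eqref{block}.

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $n=2m+1$, $x=(x_1,\ldots,x_m)$, $w=(x,y)$ and $z=(x,\x,y)$. By continuity, we may assume that the entries of $z$ are distinct.

Let $\phi_0,\ldots,\phi_{2m}$ be any functions on the unit circle with $\phi_j(\bar u)=(-1)^j\phi_j(u)$. Place the even-indexed columns of the matrix $(\phi_j(z_i))$ first. Subtracting the second block of rows from the first gives
\[\det\begin{pmatrix}P&Q\\P&-Q\\r&s\end{pmatrix}
=\det\begin{pmatrix}0&2Q\\P&-Q\\r&s\end{pmatrix}
=\pm2^m\det\begin{pmatrix}P\\r\end{pmatrix}\det Q.\]
Here $P=(\phi_{2j}(x_i))$ is $m\times(m+1)$, $Q=(\phi_{2j-1}(x_i))$ is $m\times m$, and $(r\;s)$ is the row belonging to $y$. Thus
\begin{equation}\label{detid}
\det\bigl(\phi_j(z_i)\bigr)=\pm2^m\det\bigl(\phi_{2j}(w_i)\bigr)\,\det\bigl(\phi_{2j-1}(x_i)\bigr),
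\end{equation}
with a sign that depends only on $m$.

Let $\Delta^U(z)$, $\Delta^O(w)$ and $\Delta^S(x)$ be the three denominators in~\eqref{Weyl}. The functions $\phi_{2j}(u)=u^j+\bar u^j$, for $0\le j\le m$, and $\phi_{2j-1}(u)=u^j-\bar u^j$, for $1\le j\le m$, form a basis of the span of $u^{-m},\ldots,u^m$. So~\eqref{detid} gives
\begin{equation}\label{den}
\Delta^U(z)\doteq\Delta^O(w)\,\Delta^S(x).
\end{equation}

For the numerators, let $\Theta_j(u)=\sum_{a\in\Z}a^ju^aq^{a^2}$, so that $\Theta_j(\bar u)=(-1)^j\Theta_j(u)$. By Lemma~\ref{lemGT} with $k=0$, $\dim V_l$ is a constant multiple of $\det(l_i^{\,j})$. Here $j$ runs through $0,1,\ldots,2m$ for $\UU(n)$, through the even values in this range for $\SO(n+1)$, and through the odd values for $\Symp(m)$.

In the orthogonal case, the second determinant in the numerator of~\eqref{Weyl} changes sign under $l_{m+1}\mapsto-l_{m+1}$, whereas $\dim V_l$ and $|l|^2$ do not. It therefore contributes nothing to $Z_{\SO(n+1)}(q;w)$. Lemma~\ref{lemCB} now yields
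\begin{gather*}
Z_{\UU(n)}(q;z)\doteq\frac{\det(\Theta_j(z_i))}{\Delta^U(z)},\\
Z_{\SO(n+1)}(q;w)\doteq\frac{\det(\Theta_{2j}(w_i))}{\Delta^O(w)},\qquad
Z_{\Symp(m)}(q;x)\doteq\frac{\det(\Theta_{2j-1}(x_i))}{\Delta^S(x)}.
\end{gather*}
Taking $\phi_j=\Theta_j$ in~\eqref{detid}, and dividing by~\eqref{den}, proves~\eqref{fact2}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop}]
The map $(l_1,l_2)\mapsto(l_1+l_2,l_1-l_2)$ is a bijection from $(\Z+\frac12)^2$ to the set of ordered pairs of integers of opposite parity. If these integers are $2a$ and $2b+1$, in either order, then
\[l_1^2+l_2^2=2a^2+2b(b+1)+\tfrac12.\]
Hence,
\[B_{2,0}(q)^2=\frac14\sum_{l_1,l_2\in\Z+1/2}q^{l_1^2+l_2^2-1/2}=\frac12\sum_{a,b\in\Z}q^{2a^2+2b(b+1)},\]
which is~\eqref{B2}.

Lemma~\ref{lemGT} and $N^S_{4,0}(\rho)=1$ give $N^S_{4,0}(l)=(l_1^2-l_2^2)/2=a(2b+1)$. As $l$ ranges over $L_4^S$, each pair $(a,b)$ with $a\ge1$ and $b\ge0$ occurs exactly once. Since $|\rho|^2=\frac52$, we obtain
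\[B_{4,0}(q)=\sum_{a\ge1}a^2q^{2(a^2-1)}\;\sum_{b\ge0}(2b+1)^2q^{2b(b+1)},\]
which is~\eqref{B4}.
\end{proof}

\section{Applications}\label{applications}
We now specialize~\eqref{iso1}--\eqref{iso3}, and compare the geometry and topology of the two sides.

\subsection{Preliminary observations}\label{general}
A compact Lie group with a bi-invariant metric is a symmetric space. A Riemannian product is locally symmetric if and only if each of its factors is.

Let $G$ be a compact connected Lie group and $H$ a closed connected subgroup. Since $\pi_2(G)=0$, the homotopy sequence of $G\to G/H$ gives
\begin{equation}\label{homotopy}
\pi_1(G/H)\cong\operatorname{coker}\iota,\qquad\pi_2(G/H)\cong\ker\iota,
\end{equation}
where $\iota\colon\pi_1(H)\to\pi_1(G)$ is induced by inclusion. The determinant identifies $\pi_1(\UU(n))$ with~$\Z$. For $n\ge3$, the group $\pi_1(\SO(n))\cong\Z/2\Z$ is generated by a full rotation in one plane. The group $\Symp(m)$ is simply connected.

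We write $\Sigma=\UU(2)/\UU(1)$. This manifold is diffeomorphic to $S^3$. It is the Berger sphere obtained from the round sphere of radius $\sqrt2$ by dividing the lengths of the Hopf fibres by~$\sqrt2$. We also set
\[\sigma_j(q)=\sum_{a\ge0}(2a+1)^j\,q^{a(a+1)}.\]
Then~\eqref{PW} and the case $n=2$ of Theorem~\ref{thm1} give
\begin{equation}\label{small}
Z_{S^2}=\sigma_1,\qquad Z_{\SO(3)}=\sigma_2,\qquad Z_\Sigma=\sigma_0\sigma_1,\qquad Z_{\UU(2)}=\sigma_0\sigma_2.
\end{equation}
The last two equations can also be checked by hand, by expanding the coefficients in
\[Z_\Sigma(q)=\sum_{a,b\ge0}(a+b+1)\,q^{a(a+1)+b(b+1)},\qquad
Z_{\UU(2)}(q)=\frac12\sum_{l_1,l_2\in\Z+1/2}(l_1-l_2)^2q^{l_1^2+l_2^2-1/2}.\]

\subsection{Symmetric spaces}
Our first application settles the question about local symmetry.

\begin{corollary}\label{corsym}
We have
\[\UU(2)\times S^2\;\sim\;\SO(3)\times\Sigma.\]
The first manifold is a symmetric space, and the second is not locally symmetric. Hence, neither symmetry nor local symmetry is audible in any dimension $d\ge6$, even among homogeneous manifolds.
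\end{corollary}
\begin{proof}
By~\eqref{small}, both manifolds have heat trace
\[\sigma_0\sigma_1\sigma_2=1+13q^2+39q^4+58q^6+162q^8+\cdots.\]
The first is a product of symmetric spaces. If the second were locally symmetric, then $\Sigma$ would be a compact simply connected symmetric space of dimension three, and hence a round sphere. The second positive eigenvalue of a round $S^3$ has multiplicity~$9$, whereas $Z_\Sigma=1+4q^2+3q^4+\cdots$. For $d>6$, multiply both manifolds by a flat torus.
\end{proof}

As an independent check, the first three heat invariants can be computed from the curvature. Both manifolds have volume $32\pi^4$, scalar curvature~$5$, and $|R|^2-|\mathrm{Ric}|^2=2$. Their Ricci eigenvalues are $(0,1,1,1,1,1)$ and $(\frac12,\frac12,\frac12,\frac12,\frac32,\frac32)$, respectively. In particular, the second manifold has positive Ricci curvature. The first has infinite fundamental group, so by Myers' theorem it carries no metric of positive Ricci curvature.

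Gordon and Sutton~\cite{GSu} proved that any family of mutually isospectral compact symmetric spaces is finite. The next result shows that the members of such a family need not be locally isometric, even when one of them has compact type.

\begin{corollary}\label{corgroups}
For $m\ge1$, we have
\[\UU(2m+1)\sim\SO(2m+2)\times\Symp(m),\]
and also
\[\UU(4)\sim\SO(5)\times\Symp(1)^\ast\times\SO(3)^\ast.\]
Hence, the spectrum of a bi-invariant metric on a compact connected Lie group does not determine the Lie algebra, or even whether it is semisimple.
\end{corollary}
\begin{proof}
Take $k=0$ in~\eqref{fact1}, and use~\eqref{Bprops} for $n=2m+1$ and~\eqref{B4} for $n=4$. The groups on the right are semisimple, and those on the left are not.
\end{proof}

\subsection{Fundamental groups and higher homotopy groups}
We turn to the question about simple connectivity.

\begin{corollary}\label{corpi}
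For every integer $r\ge0$, there are isospectral homogeneous manifolds $M$ and $N$ of dimension eight with $\pi_1(M)\cong\Z/r\Z$ and $\pi_1(N)=0$. Consequently, every finitely generated abelian group is the fundamental group of a manifold which is isospectral to a simply connected manifold.
\end{corollary}
\begin{proof}
In~\eqref{iso3}, take $m=1$ and $H=\{(u^{r+1},u^r):|u|=1\}$. Let $M$ and $N$ be the left and right sides. Both have dimension $9-1=8$. Since $r$ and $r+1$ are coprime, $u$ parametrizes the circle $H$ bijectively.

The element $\alpha(u^{r+1},u^r)$ has determinant $u^r$, so~\eqref{homotopy} gives $\pi_1(M)\cong\Z/r\Z$. The $\SO(4)$ component of the loop $\beta(u^{r+1},u^r)$ makes $r+1$ full rotations in one plane and $r$ in the other. As $2r+1$ is odd, this loop generates $\pi_1(\SO(4)\times\Symp(1))$, so $\pi_1(N)=0$. The last assertion follows by taking products.
\end{proof}

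There is also an example which involves only round spheres and Berger spheres.

\begin{corollary}
We have
\[\Sigma\times\Sigma\times(S^2)^\ast\;\sim\;(S^1)^\ast\times\Sigma^\ast\times S^2\times S^2.\]
Thus $S^3\times S^3\times S^2$ and $S^1\times S^3\times S^2\times S^2$ carry isospectral metrics.
\end{corollary}
\begin{proof}
Since $B_{2,0}=\sigma_0$, it suffices to multiply~\eqref{B2} by $\sigma_1(q)^2\sigma_1(q^2)$ and apply~\eqref{small}.
\end{proof}

Our last application lowers the dimension of the simply connected examples of~\cite{AYY} from 26 to~7, and gives examples of arbitrarily high connectivity.

\begin{corollary}\label{corhigher}
There are isospectral simply connected homogeneous manifolds of dimension seven whose second homotopy groups are $\Z$ and $\Z^2$. For every $j\ge0$, there are isospectral $(2j+1)$-connected homogeneous manifolds whose homotopy groups $\pi_{2j+2}$ are $0$ and $\Z$.
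\end{corollary}
\begin{proof}
For the first assertion, take $m=1$ and $H=T$ in~\eqref{iso3}. The maps $\iota$ in~\eqref{homotopy} are surjections $\Z^2\to\Z$ and $\Z^2\to\Z/2\Z$, whose kernels have ranks one and two.

For the second, use~\eqref{iso2} with any $m>j$. By the standard connectivity results for Stiefel manifolds~\cite[Sec.~25]{Ste}, both $\UU(2m+1)/\UU(2j+1)$ and $\Symp(m)/\Symp(j)$ are $(4j+2)$-connected, while $\SO(2m+2)/\SO(2j+2)$ is $(2j+1)$-connected with $\pi_{2j+2}\cong\Z$.
\end{proof}

Two limitations should be noted. First, our results concern the Laplacian on functions. The manifolds in Corollary~\ref{corsym} have different first Betti numbers, so they are not isospectral on $1$-forms. Second, $\UU(2)\times S^2$ has a flat local factor. We have not decided whether a symmetric space of compact type, such as a round sphere, can be isospectral to a manifold which is not locally symmetric.

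\end{document}
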